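\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\G{\Gamma}
\newcommand\g{\gamma}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\cU{\mathcal{U}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The Large Scale Geometry of Solvable Groups of Finite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated group quasi-isometric to a solvable group of finite rank is, modulo a locally finite normal subgroup, virtually solvable of finite rank. In particular, the class of virtually solvable groups of type $F_\infty$ is quasi-isometrically rigid. For finitely generated groups of affine maps of $\Q$ we prove rigidity up to commensurability, give the quasi-isometry classification, and compute the quasi-isometry groups. This removes the coprimality and integrality hypotheses from theorems of Taback and Whyte.
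\end{abstract}

\maketitle

\section{Introduction}

We study quasi-isometries of finitely generated solvable groups of finite rank. This class contains the polycyclic groups and the finitely generated solvable subgroups of $GL_n(\Q)$. The basic non-polycyclic examples are
$$\G(\Lambda)=\Z[\Lambda]\rtimes\Lambda,$$
where $\Lambda$ is a nontrivial finitely generated group of positive rationals acting by multiplication on the ring which it generates. Every finitely generated subgroup of $\mathrm{Aff}(\Q)$ is virtually abelian or commensurable to some $\G(\Lambda)$.

For $\Lambda=\langle n\rangle$ this is $BS(1,n)$, whose geometry was determined by Farb and Mosher \cite{FM1,FM2}. Taback and Whyte \cite{TW} proved classification and rigidity theorems when $\Lambda$ is generated by pairwise coprime integers. Their proofs use a cocompact action on a product of trees. No such action is available for $\Lambda=\langle 6,10\rangle$, and for $\Lambda=\langle 3/2\rangle$ the group is not even finitely presented. We treat every $\Lambda$.

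Among other groups of finite rank, rigidity is known for non-polycyclic finitely presented abelian-by-cyclic groups \cite{FM3} and for lattices in Sol and its higher rank analogues \cite{EFW,P}. A recent preprint of OpenAI \cite{O} proves that the class of virtually polycyclic groups is quasi-isometrically rigid. On the other hand, Le Boudec \cite{LB} showed that the class of all solvable groups of finite rank is not. In his examples the comparison group has an infinite locally finite normal subgroup. He proved that this is the only obstruction when the two groups are cocompact lattices in a common group. We prove that it is the only obstruction for arbitrary quasi-isometries.

\subsection{Statement of Results}

Consider the real place and the primes occurring in $\Lambda$. Call two of these places equivalent if the functions $\log|\cdot|_v$ on $\Lambda$ are positively proportional. Let $N_1,\dots,N_r$ be the products of the fields $\Q_v$ over the equivalence classes, with the distances defined in \S\ref{sec:affmodel}.

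\begin{theorem}[Quasi-isometry classification]\label{thm:class}
The groups $\G(\Lambda)$ and $\G(\Lambda')$ are quasi-isometric if and only if $\Lambda\cap\Lambda'$ has finite index in both $\Lambda$ and $\Lambda'$. In that case they are commensurable.
\end{theorem}

\begin{theorem}[Quasi-isometry group]\label{thm:QI}
$QI(\G(\Lambda))\cong Bilip(N_1)\times\cdots\times Bilip(N_r)$.
\end{theorem}

\begin{theorem}[Affine group rigidity]\label{thm:aff}
A finitely generated group $H$ quasi-isometric to $\G(\Lambda)$ has a finite normal subgroup $T$ such that $H/T$ is commensurable to $\G(\Lambda)$.
\end{theorem}

Our most general result is the following.

\begin{theorem}[Finite rank rigidity]\label{thm:main}
Let $\G$ be a finitely generated solvable group of finite rank, and let $H$ be a finitely generated group quasi-isometric to $\G$. Then $H$ has a locally finite normal subgroup $T$ such that $H/T$ is virtually a torsion-free solvable group of finite rank.
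\end{theorem}

\begin{corollary}\label{cor:Finf}
A finitely generated group quasi-isometric to a solvable group of type $F_\infty$ is virtually solvable of finite rank.
\end{corollary}

The subgroup $T$ cannot be avoided. By \cite[Theorem 3]{LB}, certain groups $\Z[\frac1n]^2\rtimes\Z$ are quasi-isometric to $\Z^2\times(F\wr\Z)$ for every group $F$ of order $n$. By \cite[Theorem 4]{LB}, Corollary \ref{cor:Finf} fails for solvable groups of finite rank and type $F_n$, for every finite $n$.

Together with the standard Poincar\'e duality argument used in \cite{O}, Corollary \ref{cor:Finf} recovers the polycyclic case. We do not use the results of \cite{O}, but we share its starting point, which goes back to Shalom \cite{S}. Reduced cohomology assigns a linear slope to each ergodic measure on a space of quasi-isometries, and a volume comparison confines the slopes to a finite group. The passage from control of height to polynomial growth of a kernel also follows \cite{O}. For real Lie groups, \cite{O} bounds the error in height pointwise. We obtain a pointwise bound only for $\G(\Lambda)$. In general we prove instead that the error has exponential tails, and this turns out to be enough.

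\subsection{Outline of the Proofs}

We replace $\G$ by a group $G$ built from real and $p$-adic unipotent groups. It has a \emph{height} homomorphism $h:G\to A$ to a vector space.

\begin{itemize}
\item {\bf Slopes preserve volume growth.} A generic quasi-isometry is asymptotically linear on heights. Furstenberg boundary maps give a counting inequality, which forces the slope to be an isometry of a polyhedral norm.

\item {\bf The error in height has exponential tails.} The same inequality shows that the error is a coboundary. It also shows that the transfer function is rarely large at a point from which the image of a ray does not backtrack. An entropy estimate finds such a point near every peak of the transfer function.

\item {\bf Quasi-isometries of $\G(\Lambda)$ are products.} For these groups we compare neighboring boxes, in the spirit of \cite{EFW,P}, to pass from generic quasi-isometries to all of them.

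\item {\bf Rigidity.} A finite index subgroup of $H$ maps to $A$. By the tail estimate, finitely generated subgroups of the kernel have polynomial growth of bounded degree. For $\G(\Lambda)$ we identify the kernel using \cite{MSW} and a count of indices.
\end{itemize}

\section{Preliminaries}

\subsection{Definitions and Notation}

A group has \emph{finite rank} if there is a bound on the number of elements needed to generate its finitely generated subgroups. Locally compact groups are second countable. Compactly generated groups carry word metrics, and $|x|=d(1,x)$. The group $QI(X)$ consists of the self quasi-isometries of $X$ modulo bounded distance. The positive constants $C$ and $c$ may change from line to line. A family of random variables is \emph{tight} if it is bounded in probability.

\medskip\noindent{\bf Definition.} A \emph{coupling} of compactly generated groups $G$ and $H$ is a second countable locally compact space $\Omega$ with commuting, continuous, free, proper, cocompact actions of $G$ on the left and $H$ on the right. Exchanging the two sides gives the \emph{opposite} coupling.
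\medskip

We identify the compact $H$-space $Z=G\backslash\Omega$ with a relatively compact Borel cross-section, and write
$$zx=\alpha(z,x)\,(z\cdot x),\qquad z,\ z\cdot x\in Z,\quad x\in H,\quad\alpha(z,x)\in G.$$
The maps $\alpha(z,\cdot)$ are quasi-isometries with uniform constants. If both groups are unimodular, an invariant probability measure $m$ on $Z$ gives a Radon measure $dM=dy\,dm$ on $\Omega=GZ$ invariant under both actions. This in turn gives a finite invariant measure on $\Omega/H$, which is ergodic if $m$ is.

We use Mautner's lemma: in a unitary representation, a vector fixed by $g$ is fixed by every element contracted by $g$ or $g^{-1}$. We also use that a quasimorphism from an amenable group to $\R^k$ is a bounded distance from a homomorphism.

\subsection{Previous results}

\subsubsection{Solvable and elementary amenable groups}

\begin{theorem}\label{thm:alg}
\begin{enumerate}
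\item {\rm\cite{KL,LR}} A finitely generated solvable group of finite rank is virtually a quotient of a finitely generated solvable subgroup of some $GL_n(\Q)$.
\item {\rm\cite{HL,W}} An elementary amenable group of finite Hirsch length has a locally finite normal subgroup with quotient virtually torsion-free solvable of finite rank.
\item {\rm\cite{K}} An elementary amenable group of type $F_\infty$ has a bound on the orders of its finite subgroups. A solvable group of type $F_\infty$ has finite rank.
\end{enumerate}
\end{theorem}

\subsubsection{Couplings and cocycles}

\begin{theorem}\label{thm:coupling}
Quasi-isometric compactly generated groups admit a coupling {\rm\cite{BR,KKR}}. If one of them is amenable and unimodular, so is the other {\rm\cite[\S4.F]{CH}}.
\end{theorem}

\begin{theorem}[\cite{CT} Theorem 4]\label{thm:CT}
Let $G=ED$, where $D$ is a closed compactly generated nilpotent subgroup, and $E$ is a closed finite direct product of unipotent groups over local fields of characteristic zero, each normalized by $D$. Suppose $E$ is a product of finitely many subsets, each contracted by an element of $D$. Then every continuous cocycle in a unitary representation of $G$ without invariant vectors is a limit of coboundaries, uniformly on compact sets.
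\end{theorem}

\begin{theorem}[\cite{MS}]\label{thm:MS}
A real cocycle $v(z,x)$ over a probability preserving action is a measurable coboundary if the family of functions $v(\cdot,x)$ is tight.
\end{theorem}

Ergodicity is not needed here. In $L^2$ of the skew product $Z\times\R$, the element of least norm in the closed convex hull of the orbit of $e^{-|t|}$ is invariant, and it is nonzero on almost every fiber. The fiberwise median of its square is a transfer function.

\subsubsection{Bilipschitz maps of $\Q_n$}

\begin{theorem}[Cooper, appendix to \cite{FM1}]\label{thm:cooper}
If $\Q_m$ and $\Q_n$ are bilipschitz equivalent, then $m$ is a rational power of $n$.
\end{theorem}

\begin{theorem}[\cite{MSW} Theorem 7]\label{thm:MSW}
An action on $\Q_n$ by uniform quasi-similarities which is cocompact on distinct pairs is bilipschitz conjugate to an action by similarities on some $\Q_m$.
\end{theorem}

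\section{The Geometric Models}

\subsection{The model of a group of finite rank}

Let $\cU=\prod_vU_v$ be a finite product over places of $\Q$, where $U_v$ is a unipotent group over $\Q_v$. We norm it through its Lie algebra. Suppose that $\Z^k$ acts on each $U_v$, and that the Lie algebra is a direct sum of \emph{weight spaces} $\mathfrak u_{v,\chi}$, $\chi\in\mathrm{Hom}(\Z^k,\R)$. We require that $a\in\Z^k$ act on $\mathfrak u_{v,\chi}$ by a scalar of absolute value $e^{\chi(a)}$, and trivially if $\chi=0$. Let $U^0$ be the subgroup of weight zero. Let $E$ be the closed normal subgroup generated by the other weight spaces, so that $\cU=EU^0$.

\medskip\noindent{\bf Definition.} A \emph{model group} is a closed unimodular subgroup $G=ED$ of $\cU\rtimes\Z^k$, where $D$ is a closed compactly generated subgroup of $U^0\times\Z^k$ which maps onto $\Z^k$.
\medskip

Note that $D$ is nilpotent. The following construction is a variant of those in \cite{CT}.

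\begin{lemma}\label{lem:model}
A finitely generated solvable group $\G$ of finite rank is quasi-isometric to a model group.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:alg} we may take $\G=\tilde\G/\Xi$ with $\tilde\G\le GL_n(\Q)$. We may replace $\tilde\G$ by any finitely generated subgroup whose image has finite index in $\G$. So assume that its Zariski closure is a connected group $\mathbf U\rtimes\mathbf T$, and that $\Delta=\tilde\G\cap\mathbf U$ has quotient $\Z^k$. Passing to a rational complement of the image of $\Xi$ in $\Z^k$, we may also assume $\Xi\le\Delta$. Write $\g=u(\g)t(\g)$ with $u(\g)\in\mathbf U$ and $t(\g)\in\mathbf T$.

Take $U_v=\mathbf U(\Q_v)$, for $v=\infty$ and the primes dividing denominators in $\tilde\G$. Decompose the Lie algebras according to the absolute values of the eigenvalues of $t$. After passing to finite index, the action of $t$ factors as $s\cdot c$. Here $s$ acts on the weight spaces by positive reals or powers of $p$, and $c$ takes values in a compact abelian group $K$ of automorphisms commuting with $s$. We take $K$ to be the closure of the image of $c$.

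The Zariski closure $\mathbf V$ of $\Delta$ has abelian quotient, so its points contain $E$. Let $\bar\Delta$ be the closure of $\Delta$ in $\prod_pU_p$. A finitely generated Zariski dense subgroup of $\Delta$ is a cocompact lattice in $\mathbf V(\R)$ and has compact open closure in $\prod_p\mathbf V(\Q_p)$. Hence $\bar\Delta$ is open in the latter group, and $\Delta$ is a cocompact lattice in $\mathbf V(\R)\times\bar\Delta$. Since $\tilde\G$ normalizes $\bar\Delta$, it contains the contraction groups there of all elements of $\tilde\G$. It therefore contains the nonarchimedean part $E_f$ of $E$.

Choose a compact $K$-invariant subgroup $O$ of the nonarchimedean part of $U^0$ such that $E_fO$ contains $u(\g)$ for each generator $\g$, and so for all $\g$. Let $G$ consist of the $(u,\g\Delta)\in\cU\rtimes_s\Z^k$ such that $u$ has nonarchimedean part in $E_fO$ and real part in $\mathbf V(\R)u(\g)$. Then $\g\mapsto(u(\g),\g\Delta,c(\g))$ embeds $\tilde\G$ as a cocompact lattice in $G\rtimes K$. We have $G=ED$ with $D=G\cap(U^0_\infty\times O\times\Z^k)$.

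As with $\Delta$, the group $\Xi$ is cocompact in the product of its real Zariski closure and its closure in $\prod_pU_p$. A closed subgroup of a $p$-adic unipotent group which contains no line is compact. So the lines in this product generate a cocompact subgroup $J$, which is algebraic at each place. It is normalized by $\tilde\G$, hence by $\cU$, $s$ and $K$. Thus $\G$ is quasi-isometric to $G/J\le(\cU/J)\rtimes\Z^k$, which is unimodular by Theorem \ref{thm:coupling}.
\end{proof}

Fix a model group $G$. Let $A$ be the dual of the span of the weights, and let $h:G\to A$ be the natural homomorphism, the \emph{height}. We assume $A\ne0$, since otherwise $G$ is nilpotent and Theorem \ref{thm:main} follows from \cite{G}. Functions on $A$ are regarded as functions on $G$ through $h$. By unimodularity the weights, counted with multiplicity, sum to zero. Hence
$$\rho(a)=\sum_{v,\chi}\dim(\mathfrak u_{v,\chi})\max(\chi(a),0)$$
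is a polyhedral norm on $A$, and its group of linear isometries is finite.

A \emph{chamber} $\cC$ is a component of the complement of the kernels of the nonzero weights. The chambers are the open domains of linearity of $\rho$, so isometries permute them. Write $\xi=\xi_\cC$ for the linear form equal to $\rho$ on $\cC$. These forms span $A^*$, and $\xi_{-\cC}=-\xi_\cC$. An element of $D$ is \emph{regular} if its height lies in a chamber. Let $E^+$ and $E^-$ be the subgroups on which the weights are positive and negative on $\cC$, and put $P=E^+(E\cap U^0)D$.

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item $E$ is a product of finitely many copies of $E^\pm$. There are $g_1,\dots,g_l\in D$, with heights in $\cC$, such that each element of $G$ is a product of boundedly many powers of the $g_i$ and elements of a fixed compact set.
\item If $g\in D$, $h(g)\in\cC$ and $p\in P$, then $|g^{-t}pg^t|=o(t)$ as $t\to+\infty$.
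\item For each $C_1$ there is $d$ with the following property. Given a compact $Q\subset G$, consider the paths from $1$ with at most $n$ steps, all in $Q$, along which $\rho\le C_1\log n$. Their endpoints are covered by $O_Q(n^d)$ unit balls.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Lie algebra of $E$ has a basis, adapted to its lower central series, of iterated brackets of vectors of nonzero weight. Replace brackets by group commutators, scale the first entries, and correct one layer at a time. This writes any $e\in E$ as a product of boundedly many elements of $E^\pm$, with coordinates polynomial in those of $e$. Each factor is the conjugate of a bounded element by a power of $g$, where $h(g)\in\cC$. In particular $G$ is compactly generated and $|e|\le C\log(2+\|e\|)$.

The group $D$ is the product of a finitely generated subgroup and a compact set. After adjoining $g$ and multiplying by powers of it, the generators have heights in $\cC$. Finally, a finitely generated nilpotent group is a finite product of cyclic groups generated by members of any given generating set.

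(2) Elements of $E^+$ are contracted. For $p\in E\cap U^0$ the norm of $g^{-t}pg^t$ grows polynomially, so its length is $O(\log t)$. For $p\in D$, work in the nilpotent group $\langle g,p\rangle$. The Malcev coordinates of $g^{-t}pg^t$ in the $j$-th layer are $O(t^{j-1})$, so its length is $o(t)$.

(3) Write the steps as $e_jd_j$ with bounded factors, and put $\delta_j=d_1\cdots d_j$. The endpoint is $\delta_ne$, where $e$ is the product of the conjugates of the $e_j$ by $\delta_n^{-1}\delta_{j-1}$. These conjugators have height $O(\log n)$, and their $U^0$ components have polynomial norm. So $\|e\|=O_Q(n^C)$ with $C$ independent of $Q$. As $D$ has polynomial growth, the claim follows.
\end{proof}

\subsection{Boundaries}\label{sec:bdry}

The \emph{boundary} associated to $\cC$ is $\partial=G/P=\cU/U^0E^+$, with base point $o$. The group $E^-$ acts on it simply transitively. Its Haar measure satisfies $\vol(xS)=e^{-\xi(x)}\vol(S)$ for $x\in G$. Primes on $\xi,P,\partial,o$ will refer to a second chamber $\cC'$.

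At each place, the constants and the coordinates of $E^-$ generate a finite dimensional $(\cU\rtimes\Z^k)$-module of polynomial functions on $\partial$. Evaluation embeds $\partial$ in an affine hyperplane of the dual module. Thus $\partial$ is a closed subset of a product of vector spaces, with $o=0$, on which $G$ acts affinely. A ball of radius $r\geq1$ has volume at most $Cr^C$. The linear part $\ell(x)$ of the action is triangular. Its diagonal entries have absolute values $e^{\lambda(x)}$, where each \emph{diagonal weight} $\lambda$ is a nonempty sum of weights of $E^-$, and so is negative on $\cC$.

Let $y_0=1,y_1,\dots$ be a path with bounded steps, and put $b_t=h(y_t)$. Multiplying out triangular matrices gives
\begin{equation}\label{eq:tri}
\begin{gathered}
\|y_{t+1}o-y_to\|\le C\|\ell(y_t)\|,\\
\|\ell(y_t)\|\le C(1+t)^q\max\exp\sum_{j=1}^q\lambda_j(b_{t_j}-b_{t_{j-1}}).
\end{gathered}
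\end{equation}
Here $q$ is the dimension, and the maximum is over diagonal weights $\lambda_j$ and subdivisions $0=t_0\le\dots\le t_q=t$. If $b_t/t$ converges to a point of $\cC$, then $\ell(y_t)$ decays exponentially. In that case $y_t$ contracts each bounded subset of $\partial$ to the point $\lim y_to$. A second path at distance $o(t)$ has the same limit.

\subsection{The model of $\G(\Lambda)$}\label{sec:affmodel}

Put $N=\R\times\prod_p\Q_p$, the product over the primes occurring in $\Lambda$. Then $\G(\Lambda)$ is a cocompact lattice in the model group $G=N\rtimes\Lambda$. Here $E=N$, $D=\Lambda$, $A=\Lambda\otimes\R$, and the weights are the $\log|\cdot|_v$.

Write $N=\prod N_i$ as in the introduction. Let $\chi_i$ be the sum of the weights in the $i$-th class, so that $\log|\cdot|_v=\delta_v\chi_i$ with $\delta_v>0$ and $\sum\chi_i=0$. We measure distance in $N_i$ by $\|x\|=\max_v|x_v|_v^{1/\delta_v}$. An element $a\in\Lambda$ multiplies distances by $e^{\chi_i(a)}$, and a ball has measure comparable to its radius.

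The valuations of the primes in a class are positive integer multiples $e_pu_i$ of one surjection $u_i:\Lambda\to\Z$. The integers $n_i=\prod p^{e_p}$ are pairwise coprime, and $a=\prod n_i^{u_i(a)}$ for $a\in\Lambda$. If the class omits the real place, then $N_i$ is bilipschitz equivalent to $\Q_{n_i}$. The real place forms a class by itself unless $\Lambda=\langle m/n\rangle$ with $m>n>1$ coprime. In that case the factors are $\R\times\Q_n$ and $\Q_m$.

For $y=(x,a)$ and $y'=(x',a')$ in $G$, define the $i$-th \emph{separation}
$$s_i(y,y')=\max\{\log\|x_i-x_i'\|,\ \chi_i(y),\ \chi_i(y')\}.$$
The following facts are immediate after left translation to $y=1$, and from the triangle inequality in each $\Q_v$.
\begin{enumerate}
\item[(S1)] $0\le s_i(y,y')-\chi_i(y)\le Cd(y,y')+C$. Conversely, a bound on these differences for all $i$ gives a bound on $d(y,y')$.
\item[(S2)] $s_i(y_0,y_t)\le\max_js_i(y_j,y_{j+1})+C\log(t+1)$ for any $y_0,\dots,y_t$.
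\item[(S3)] The set $\{y':\sum_is_i(y,y')\le R\}$ is covered by $e^{R+o(R)}$ unit balls.
\end{enumerate}

\section{The Structure of Quasi-Isometries}

Throughout this section $\Omega$ is a coupling of a model group $G$ with itself.

\subsection{Slopes}

Let $V=\mathrm{Hom}(G,\R)^*$, a finite dimensional space, and let $\tilde h:G\to V$ be the natural map. The height factors through $\tilde h$. Since $\tilde h$ kills $E$, the set $\tilde h(D)$ meets every nonempty open cone in $V$. A partition of unity gives a continuous $u:\Omega\to V$ with $u(y\omega)=\tilde h(y)+u(\omega)$. Then $\tilde b(z,x)=u(zx)-u(z)$ is a continuous cocycle on the compact space $Z$, at bounded distance from $\tilde h\alpha$. Let $b$ be its image in $A$. For an invariant probability measure $m$, the mean of $\tilde b(\cdot,x)$ is a homomorphism in $x$, and we write it as $\tilde L\tilde h(x)$ with $\tilde L$ linear. The next lemma is Shalom's argument \cite{S}.

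\begin{lemma}\label{lem:slope}
If $m$ is ergodic, then $\tilde b(z,g^t)/t\to\tilde L\tilde h(g)$ almost everywhere, for each $g\in G$. The map $\tilde L$ is invertible, and the corresponding map for the opposite coupling is $\tilde L^{-1}$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:CT} applies by Lemma \ref{lem:geom}(1). So there are $u_j=u-\psi_j$, with $\psi_j\in L^2(Z;V)$, such that $u_j(\omega x)-u_j(\omega)\to\tilde L\tilde h(x)$ in $L^2(Z)$, uniformly for $x$ in compact sets. This identifies the Birkhoff limit.

Choose a continuous compactly supported $\varphi\ge0$ on $\Omega$ with $\int_G\varphi(\omega x)\,dx=1$, and put
$$w_j(\omega)=\int_G\varphi(\omega x)\bigl(u_j(\omega x)-\tilde L\tilde h(x)\bigr)\,dx .$$
Then $w_j(\omega x)=w_j(\omega)+\tilde L\tilde h(x)$, and $w_j-u_j\to0$ in $L^1_{loc}(\Omega)$. Hence the mean over $\Omega/G$ of $w_j(y\omega)-w_j(\omega)$ tends to $\tilde h(y)$. Let $\bar u$ be continuous with $\bar u(\omega x)=\bar u(\omega)+\tilde h(x)$. The mean of $\bar u(y\omega)-\bar u(\omega)$ is $\bar L\tilde h(y)$, where $\bar L$ is the map for the opposite coupling. As $w_j-\tilde L\bar u$ is an integrable function on $\Omega/G$, we get $\tilde L\bar L=1$.
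\end{proof}

Suppose that $g\in D$, $h(g)\in\cC$, and $b(z,g^t)/t$ converges almost everywhere to a point of $\cC'$. By \S\ref{sec:bdry} and Lemma \ref{lem:geom}(2), the formula $\beta(yz)=y\lim_t\alpha(z,g^t)o'$ defines a Furstenberg map
$$\beta:\Omega\to\partial',\qquad\beta(y\omega p)=y\beta(\omega)\quad(y\in G,\ p\in P)$$
on an invariant conull set. If the same hypothesis holds for the opposite coupling, with the chambers exchanged, we get
$$\bar\beta:\Omega\to\partial,\qquad\bar\beta(p'\omega x)=x^{-1}\bar\beta(\omega)\quad(p'\in P',\ x\in G).$$
Fix a compact symmetric neighborhood $U$ of $1$ in $G$.

\begin{lemma}[Counting]\label{lem:count}
Let $m$ be invariant, and suppose that $\bar\beta$ exists. There are sets $Y\subset Z$ of measure arbitrarily close to $1$, and constants $C_Y$, such that for all $x\in G$ and all balls $S\subset\partial'$,
$$\int_{\{z\,:\ z\cdot x\in Y,\ \alpha(z,x)Uo'\subset S\}}e^{\xi(x)-\xi'(\alpha(z,x))}\,dm(z)\le C_Y\vol(US).$$
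\end{lemma}

\begin{proof}
Take a large compact $S_1\subset\partial$ and put $Y_1=\{\omega\in UZ:\bar\beta(\omega)\in S_1\}$. Let $Y$ be the set of $z$ with $kz\in Y_1$ for at least half of the $k\in U$. Consider
$$I=\int_{UZ}\int_G\mathbf 1[y^{-1}\omega x\in Y_1]\;\mathbf 1[yo'\in US]\;e^{-\xi'(y)}\,dy\,dM(\omega).$$
Substitute $\omega=kz$ and $y=k\alpha(z,x)k'^{-1}$ with $k,k'\in U$, so that $y^{-1}\omega x=k'(z\cdot x)$. This shows that the integral in the statement is at most $Ce^{\xi(x)}I$.

The measure $e^{-\xi'(y)}dy$ disintegrates as $\vol$ on $G/P'$ and left Haar measure on $P'$. Fix a coset $yP'$ in $US$. By properness, the set of $p'\in P'$ with $p'^{-1}y^{-1}\omega x\in Y_1$ has uniformly bounded left Haar measure. It is empty unless $\bar\beta(y^{-1}\omega)\in xS_1$. Let $U^-$ be a compact neighborhood of $1$ in $E^-$. Translating $\omega$ on the right by $n\in U^-$ and integrating over $n$ gives
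$$\vol(U^-)\,M\{\omega\in UZ:\bar\beta(y^{-1}\omega)\in xS_1\}\le M(UZU^-)\vol(xS_1)=Ce^{-\xi(x)}.$$
Hence $I\le Ce^{-\xi(x)}\vol(US)$.
\end{proof}

\begin{corollary}\label{cor:isom}
For ergodic $m$, the map $\tilde L$ descends to a linear isometry $L$ of $(A,\rho)$.
\end{corollary}

\begin{proof}
Regard $\rho$ as a seminorm on $V$. Take $g\in D$ such that $\tilde h(g)$ lies over a chamber $\cC$ and $\tilde L\tilde h(g)$ lies over a chamber $\cC'$. The directions of such $g$ are dense. There is $g'\in D$ with $\tilde h(g')$ in the same open cone as $\tilde L\tilde h(g)$, meaning that it lies over $\cC'$ and $\tilde L^{-1}\tilde h(g')$ lies over $\cC$. By Lemma \ref{lem:slope}, both $\beta$ and $\bar\beta$ exist.

For a large ball $S$, most $z$ satisfy $\alpha(z,g^t)Uo'\subset S$ for all $t\ge0$. Lemma \ref{lem:count} with $x=g^t$ and $t\to\infty$ now gives $\xi'(\tilde L\tilde h(g))\ge\xi(g)$. Thus $\rho\circ\tilde L\ge\rho$. The opposite coupling gives the reverse inequality.
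\end{proof}

We call $L$ the \emph{slope} of $m$. Let $W$ be the finite group generated by all slopes, for all couplings of $G$ with itself. For regular $g$, let $\Pi_g$ be the convex hull of $Wh(g)$.

\begin{lemma}\label{lem:mean}
If a probability measure $\nu$ on $Z$ is invariant under $E$ and a regular element $g$, then $\int b(z,g)\,d\nu\in\Pi_g$.
\end{lemma}

\begin{proof}
For $G$-invariant $\nu$ this follows by ergodic decomposition. In general, let $D_i$ be generated by $g$ and the $i$-th term of the upper central series of $D$. Then $D_i$ is normal in $D_{i+1}$. Suppose $\nu$ is $ED_i$-invariant and $d\in D_{i+1}$. The translate $\nu d$ is again $ED_i$-invariant. It gives $b(\cdot,g)$ the same mean, because $b(z,dg^t)-b(z,g^t)=o(t)$ uniformly by Lemma \ref{lem:geom}(2). By amenability, some $ED_{i+1}$-invariant measure has this mean. Now induct on $i$.
\end{proof}

The next proof is a form of the familiar principle that maximal entropy forces invariance under stable and unstable subgroups.

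\begin{lemma}[Large deviations]\label{lem:LD}
Let $m$ be invariant, $g$ regular and $\delta>0$. Then
$$m\{z:\dist(b(z,g^R),R\Pi_g)>\delta R\}\le Ce^{-cR}\qquad(R\ge1).$$
\end{lemma}

\begin{proof}
Otherwise, along a sequence $R\to\infty$, there are sets of measure $e^{-o(R)}$ on which $b(z,g^R)/R$ lies in one closed ball disjoint from $\Pi_g$. Let $\eta_R$ be $m$ conditioned on such a set, and let $\nu$ be a weak limit of $\frac1R\sum_{t<R}\eta_Rg^t$. Then $\nu$ is $g$-invariant and $\int b(z,g)\,d\nu\notin\Pi_g$. We contradict Lemma \ref{lem:mean} by showing that $\nu$ is $E$-invariant.

Let $n\in E^-$, for the chamber of $g$, and put $n_t=g^tng^{-t}$. With $R$ fixed, define $\eta_t=\frac12(\eta_{t+1}+\eta_{t+1}n_t)$ for $t=R-1,\dots,0$. Let $\mathcal H$ denote relative entropy with respect to $m$. It is nonnegative and translation invariant, and $\mathcal H(\eta_R)=o(R)$. Pinsker's inequality gives $\mathcal H(\eta_{t+1})-\mathcal H(\eta_t)\ge\frac12\|\eta_{t+1}-\eta_t\|^2$. Hence
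$$\sum_{t<R}\|\eta_{t+1}-\eta_t\|=o(R).$$
The measure $\eta_{t+l}g^t$ is an average of translates of $\eta_Rg^t$ by products of distinct $n_j$ with $j\ge l$. These products tend to $1$ uniformly as $l\to\infty$. Letting $R\to\infty$ and then $l\to\infty$, we see that $\nu$ is also the limit of $\frac1R\sum_{t<R}\eta_{t+1}g^t$. But $\|\eta_{t+1}g^tn-\eta_{t+1}g^t\|=2\|\eta_{t+1}-\eta_t\|$, so $\nu n=\nu$. Reversing time gives invariance under $E^+$.
\end{proof}

\subsection{The error in height}

\begin{theorem}[Exponential tails]\label{thm:tails}
Let $m$ be any invariant probability measure on $Z$. There are a measurable invariant function $L:Z\to W$ and a measurable function $\psi:Z\to A$ such that, for each $x\in G$ and almost every $z$,
$$h(\alpha(z,x))=L_zh(x)+\psi(z\cdot x)-\psi(z).$$
Moreover, there are invariant sets of measure arbitrarily close to $1$ on each of which $m\{\rho(\psi)>s\}\le Ce^{-cs}$.
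\end{theorem}

\begin{proof}
Let $L_z$ be the slope of the ergodic component of $z$. Restricting to invariant sets, we may assume it is constant. Fix a chamber $\cC$ and put $\cC'=L\cC$, so that $\xi'\circ L=\xi$. Both $\beta$ and $\bar\beta$ exist. Since the forms $\xi'$ span $A^*$, it suffices to treat the real cocycle
$$v(z,x)=\xi'(\alpha(z,x))-\xi(x).$$
Fix $g\in D$ with $h(g)\in\cC$. Write $Tz=z\cdot g$ and $v_t=v(\cdot,g^t)$. The function $v_1$ is bounded, and $v_t=o(t)$ almost everywhere.

\smallskip\noindent\emph{Step 1: $v$ is a coboundary.}
As in Corollary \ref{cor:isom}, there are sets $Y$ of measure arbitrarily close to $1$ with
$$\sup_{t\ge0}\int_{Y\cap T^{-t}Y}e^{-v_t}\,dm<\infty.$$
For $0<\sigma<1$ consider the Poincar\'e series $J=\sum_{t\ge0}e^{-\sigma t-v_t}\mathbf 1_Y\circ T^t$. It is finite almost everywhere, and $\int_Y\sigma J\le C$. It is positive on the $T$-invariant set $Y^*$ of points which visit $Y$ infinitely often. From $J=\mathbf 1_Y+e^{-\sigma-v_1}J\circ T$ we get, on $Y^*$,
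$$\log J\circ T-\log J=v_1+\sigma-w,\qquad w=-\log(1-\mathbf 1_Y/J)\ge\mathbf 1_Y/J.$$
A coboundary which is bounded above has integral zero. So $\int_{Y^*}w\le\sigma$, and hence $\int_Y(\sigma J)^{-1}\le1$. It follows that $|\log\sigma J|>s$ on a subset of $Y$ of measure at most $Ce^{-s}$, uniformly in $\sigma$.

On $Y^*$, the function $v_t$ differs from $\log(\sigma J)\circ T^t-\log(\sigma J)$ by a function of $L^1$ norm at most $2t\sigma$. Letting $\sigma\to0$ with $t$ fixed, we get
$$m\{z\in Y\cap T^{-t}Y:|v_t|>2s+1\}\le Ce^{-s},$$
with $C$ independent of $t$. Thus the $v_t$ are tight. This holds for every $g\in D$ with height in $\cC$. By Lemma \ref{lem:geom}(1) and the cocycle identity, $v$ is tight on all of $G$. Theorem \ref{thm:MS} gives $v(z,x)=\phi(z\cdot x)-\phi(z)$ for a measurable $\phi$.

\smallskip\noindent\emph{Step 2: $\phi$ is rarely large where $\beta$ is small.}
Take $Y$ from Lemma \ref{lem:count} and put $f=\mathbf 1_Y\min(1,e^{-\phi})$. Apply that lemma with $x=dg^t$, $d\in D$, and with $S$ the ball of radius $r\ge1$ about $o'$. If $\|\beta(z)\|<r$, then $\alpha(z,dg^t)Uo'\subset S$ for large $t$. Averaging over $t$ and using Fatou's lemma gives
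$$\int_{\{\|\beta\|<r\}}e^{\phi(z)}f^*(z\cdot d)\,dm\le Cr^C,$$
where $f^*$ is the Birkhoff average of $f$ under $T$, and $C$ is independent of $d$.

The closed convex hull in $L^2$ of the $D$-translates of $f^*$ contains a $D$-invariant function. By Mautner's lemma this function is $G$-invariant, so it is the conditional expectation of $f$ on the $G$-invariant sets. It is positive almost everywhere on $Y$, and by Fatou's lemma it may replace $f^*(z\cdot d)$ above. Restrict to an invariant set, of measure close to $1$, on which it is bounded below. There we have
\begin{equation}\label{eq:jac}
\int_{\{\|\beta\|<r\}}e^{\phi}\,dm\le Cr^C\qquad(r\ge1).
\end{equation}
Restricting further, we arrange the same for the data $(-\cC,g^{-1},-\phi)$.

\smallskip\noindent\emph{Step 3: a bound for $\beta$.}
Put $b_t=h(\alpha(z,g^t))$ and $\phi_t=\phi(T^tz)$, so that $\xi'(b_t)=t\rho(g)+\phi_t-\phi_0$. For $0<\delta<1$ let $\tau(z)\ge0$ be the least number such that
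$$\dist\bigl(b_{t'}-b_t,\ (t'-t)\Pi_g\bigr)\le\tau+\delta t'\qquad\text{for all }0\le t\le t'.$$
For large $s$, this distance can exceed $s+\delta t'$ only if $t'-t\ge c(s+\delta t')$. Summing the estimate of Lemma \ref{lem:LD} over $t$ and $t'$ gives
\begin{equation}\label{eq:tau}
m\{\tau>s\}\le C_\delta e^{-c_\delta s}.
\end{equation}
From now on, constants without a subscript $\delta$ do not depend on $\delta$.

Each vertex of $\Pi_g$ either lies in $\cC'$, or lies in another chamber and satisfies $\xi'<\rho(g)$. So there are $\kappa,C_0>0$ such that, on $\Pi_g$,
$$\xi'\le\rho(g)\qquad\text{and}\qquad\lambda\le-\kappa+C_0(\rho(g)-\xi')$$
for all diagonal weights $\lambda$ of $\partial'$. For $0\le t\le t'$ this gives
\begin{align}
\phi_{t'}-\phi_t&\le C(\tau+\delta t'),\label{eq:rise}\\
\lambda(b_{t'}-b_t)&\le-\kappa(t'-t)+C_0(\phi_t-\phi_{t'})+C(\tau+\delta t').\notag
\end{align}
When the second inequality is inserted in \eqref{eq:tri}, the terms in $\phi$ telescope. Put $\eta=\kappa/(4C_0)$. For small $\delta$ and any $s_0\geq0$ we conclude:
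\begin{equation}\label{eq:beta}
\text{if }\phi_0-\phi_t\le\eta t+s_0\text{ for all }t\ge0,\text{ then }\|\beta(z)\|\le Ce^{C(\tau+s_0)}.
\end{equation}

\noindent\emph{Step 4: peaks are rare.}
For an integer $s\ge1$, call $z$ an \emph{$s$-peak} if $s\le|\phi_0|<s+1$ and $|\phi_t|\le|\phi_0|+\delta|t|$ for all $t\in\Z$. Assume $\delta\le\eta/3$ and put $n=\lceil3s/\eta\rceil$. Suppose that $T^nz$ is an $s$-peak with $\phi_n>0$, and that $\tau(z)\le\delta s$.

For $0\le t\le n$, the peak condition bounds $\phi_t$ above and \eqref{eq:rise} bounds it below. The result is $|\phi_t-s|\le C\delta s+1$. For $t>n$, the peak condition gives
$$\phi_0-\phi_t\le2s+\delta t+C\delta s+2\le\eta t+C\delta s+2.$$
By \eqref{eq:beta}, $\|\beta(z)\|\le Ce^{C\delta s}$, while $\phi(z)\ge s-C\delta s-1$. By \eqref{eq:jac}, such $z$ form a set of measure at most $Ce^{-s+C\delta s}$. Now fix $\delta$ with $C\delta<1/2$. Together with \eqref{eq:tau}, this shows that the positive $s$-peaks have measure exponentially small in $s$. The data $(-\cC,g^{-1},-\phi)$ give the same for negative peaks.

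For almost every $z$, the function $|\phi_t|-\delta|t|$ attains its maximum at some $t\in\Z$. If $|\phi(z)|\ge s\geq1$, then $T^tz$ is an $s'$-peak for some $s'>s+\delta|t|-1$. Summing over $t$ and $s'$ gives $m\{|\phi|\ge s\}\le Ce^{-cs}$.
\end{proof}

\subsection{Quasi-isometries of $\G(\Lambda)$}

For the rest of this section $G=N\rtimes\Lambda$.

\begin{lemma}\label{lem:rays}
The group $W$ permutes the rays $\R_{>0}\chi_i$.
\end{lemma}

\begin{proof}
Let $L$ be the slope of an ergodic measure, and suppose that $\chi_j\circ L$ is on none of these rays. If $g\in\Lambda$ and $\chi_j(Lg)<0$, the $N_j$-coordinate of $\alpha(z,g^t)$ converges almost everywhere, to $\beta_g(z)$ say. Extend $\beta_g$ equivariantly to $\Omega$. It is right invariant under $\Lambda$, and under $N_i$ whenever $\chi_i(g)>0$. For a second such element $g'$,
$$\|(\beta_g-\beta_{g'})(z)\|=e^{\chi_j(\alpha(z,g^t))}\|(\beta_g-\beta_{g'})(z\cdot g^t)\|,$$
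which tends to $0$ in measure. So $\beta_g$ does not depend on $g$. For each $i$ we can choose $g$ with $\chi_j(Lg)<0<\chi_i(g)$, so $\beta_g$ is right $G$-invariant. It then pushes the measure on $\Omega/G$ to a finite translation invariant measure on $N_j$, which is absurd.
\end{proof}

\begin{proposition}[Height is preserved]\label{prop:sublin}
For each self quasi-isometry $f$ of $G$ there is $L\in W$ such that, for all $\epsilon>0$ and $x,x'\in G$,
$$\rho\bigl(hf(x')-hf(x)-L(h(x')-h(x))\bigr)\le\epsilon\,d(x,x')+C_\epsilon .$$
The constant $C_\epsilon$ depends only on $\epsilon$ and the quasi-isometry constants of $f$.
\end{proposition}

\begin{proof}
Take the space of self quasi-isometries of $\G(\Lambda)$ with given constants, and induce both actions to $G$. In the resulting coupling, $f$ is some $\alpha(z,\cdot)$, up to a left translation and a uniformly bounded error. So assume $f=\alpha(z,\cdot)$.

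Fix a regular $g\in\Lambda$, and let $U^\pm$ be the unit balls of the corresponding groups $E^\pm$. Given $x\in G$ and an integer $R$, choose $p\in g^RU^+g^{-R}$ and $q\in U^-$ uniformly and independently. The path $f(xpqg^t)$, $0\le t\le R$, begins a bounded distance from its \emph{foot} $f(xp)$ and ends a bounded distance from its \emph{head} $f(xqg^R)$. We say that a statement holds \emph{typically} if it holds up to errors $o(R)$ with probability $1-o(1)$, uniformly in $z$ and $x$. Put $\kappa=\min\{|\chi_i(wg)|:w\in W,\ 1\le i\le r\}>0$.

\smallskip\noindent\emph{Claim.} There are numbers $r_i=r_i(x,R)$ and a set of indices $I=I(x,R)$ such that typically:
\begin{enumerate}
\item[(a)] $\sum r_i=R\rho(g)$, and the $i$-th separation of two independent feet, or of two independent heads, equals $r_i$;
\item[(b)] $\chi_i(\mathrm{head})=r_i\ge\chi_i(\mathrm{foot})+\kappa R$ for $i\in I$, and the same holds with head and foot exchanged for $i\notin I$.
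\end{enumerate}

It suffices to prove this along a subsequence of any sequence of data with $R\to\infty$. With $t$ also chosen uniformly, we may assume that the law of $z\cdot xpqg^t$ converges to a measure $\nu$. This measure is invariant under $g$ and $N$. By Mautner's lemma, so is its restriction to any $g$-invariant set. Lemma \ref{lem:mean} and the ergodic theorem give $\dist(b(\cdot,g^l)/l,\Pi_g)\to0$ in $L^1(\nu)$ as $l\to\infty$. Taking moving averages over $l$ steps, we see that the height of our path typically agrees with a path whose velocity lies in $\Pi_g$. Let $r_i(p,q)$ be the maximum of $\chi_i$ along the path. Since $\sum\chi_i=0$ and $\rho\le\rho(g)$ on $\Pi_g$, typically
\begin{equation}\label{eq:upper}
\sum_ir_i(p,q)\le R\rho(g).
\end{equation}

A foot lies in any given unit ball with probability at most $Ce^{-R\rho(g)}$. By (S3), for each $p$ and $\epsilon>0$,
\begin{equation}\label{eq:lower}
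\sum_is_i(f(xp),f(xp'))\ge R\rho(g)-\epsilon R
\end{equation}
for all $p'$ outside a set of exponentially small probability. By (S2), for every $q$,
\begin{equation}\label{eq:sep}
s_i(f(xp),f(xp'))\le\max(r_i(p,q),r_i(p',q))+o(R).
\end{equation}
Given $q$ and $q'$, divide the $p$ into boundedly many classes on which all $r_i(p,q)$ and $r_i(p,q')$ vary by at most $\epsilon R$. With probability $1-o(1)$, the class of $p$ contains some $p'$ satisfying \eqref{eq:lower}. Using \eqref{eq:sep} for both $q$ and $q'$, and letting $\epsilon\to0$, we get that typically
$$\sum_i\min(r_i(p,q),r_i(p,q'))\ge R\rho(g).$$
With \eqref{eq:upper}, this shows that typically $r_i(p,q)=r_i(p,q')$. The same argument for heads gives $r_i(p,q)=r_i(p',q)$. So $r_i(p,q)$ is typically a constant $r_i$, and (a) follows from \eqref{eq:upper}--\eqref{eq:sep} and their analogues for heads.

Let $\varphi:[0,1]\to A$ be a limit of typical height paths, rescaled by $R$ and translated to start at $0$. Then $\varphi'\in\Pi_g$ almost everywhere, and
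$$\rho(g)=\sum_i\max\chi_i\varphi\le\int_0^1\rho(\varphi')\le\rho(g).$$
Equality has two consequences. First, almost every $\varphi'(t)$ is a convex combination of vectors $wg$ in a single chamber. Second, each $\chi_i\varphi$ increases up to its maximum and decreases afterwards. Thus the set $\{i:\chi_i\varphi'(t)>0\}$ can only shrink with $t$. By Lemma \ref{lem:rays} its cardinality is constant, so the set is constant. This proves (b) with a set $I$ which may depend on $(p,q)$. But $I$ can be read off from the foot alone, and also from the head alone. By independence it is typically constant, and the claim is proved.

\smallskip
We now change the box. For typical heads $y,y'$, the gap $s_i(y,y')-\chi_i(y)$ is $o(R)$ for $i\in I$, and at least $\kappa R-o(R)$ for $i\notin I$. Replace $R$ by $R'\in[(1-\eta)R,R]$, keeping $q$ and $q'$, where $\eta$ is a small constant. The heads move by at most $C\eta R$. By (S1) and (S2), the gaps change by less than $\kappa R/4$, and for $i\notin I$ the separation changes by only $O(1)$. So for large $R$ we have $I(x,R')=I(x,R)$, and $r_i(x,R')=r_i(x,R)+o(R)$ for $i\notin I$. Iterating and summing the errors gives $r_i(x,R)=\chi_if(x)+o(R)$ for $i\notin I$. Shortening the box from the other end gives $r_i(x,R)=\chi_if(xg^R)+o(R)$ for $i\in I$. By (a) and $\sum\chi_i=0$,
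\begin{equation}\label{eq:speed}
\sum_{i\in I}\bigl(\chi_if(xg^R)-\chi_if(x)\bigr)=R\rho(g)+o(R).
\end{equation}

We have seen that $I=I(x)$ is independent of $R$ for large $R$. For fixed $x'\in xE^+\Lambda$, a fixed positive proportion of the heads for $x'$ are a bounded distance from heads for $x$. Comparing gaps as $R\to\infty$ gives $I(x')=I(x)$. Using feet instead gives the same for $x'\in xE^-$. So $I$ is independent of $x$.

Let $L$ be the slope of an ergodic measure on the orbit closure of $z$. The estimate \eqref{eq:speed} passes to this closure, so $\sum_{i\in I}\chi_i(Lg)=\rho(g)=\rho(Lg)$. Hence $\sum_{i\in I}\chi_i=\xi_{L\cC}$, where $\cC$ is the chamber of $g$. Now \eqref{eq:speed} says that $\xi_{L\cC}(hf-Lh)$ changes by $o(R)$ between $x$ and $xg^R$, for each $g\in\Lambda\cap\cC$. In the present group, the exponents in Lemma \ref{lem:geom}(1) can be taken linear in the length of the element. So this function has uniformly sublinear variation on $G$. The forms $\xi_{L\cC}$ span $A^*$, and the proposition follows.
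\end{proof}

The passage from sublinear to bounded error follows the pattern of \cite{EFW}; a similar count of balls appears in \cite{DN}.

\begin{proposition}[Factor preserving]\label{prop:product}
For each self quasi-isometry $f$ of $G$ there are bijections $f_i$ of $N_i$ and an element $c\in\Lambda$ such that $f$ is a bounded distance from $(x,a)\mapsto((f_i(x_i))_i,ca)$. The map $f_i$ multiplies distances by $e^{\chi_i(c)}$ up to a bounded factor. The bounds depend only on the quasi-isometry constants.
\end{proposition}

\begin{proof}
Take $L$ from Proposition \ref{prop:sublin}. Let $j=j(i)$ be the index with $\chi_j\circ L\in\R_{>0}\chi_i$, and choose $g\in\Lambda$ with $\chi_i(g)<0$. The $N_j$-coordinate of $f(x,ag^t)$ converges, and the limit is within $Ce^{\chi_jf(x,a)}$ of the $N_j$-coordinate of $f(x,a)$. The limit does not depend on $a$ or $g$, since two such rays are joined at time $t$ by a path of length $O(t)$ on which $\chi_i\le-c't$ for some $c'>0$. For $l\ne i$ it does not depend on $x_l$, as we may take $\chi_l(g)>0$. Call it $f_i(x_i)$. By (S1), $f(x,a)$ is a bounded distance from the point at the same height with coordinates $f_i(x_i)$. The same construction for a coarse inverse gives the inverses of the maps $f_i:N_i\to N_j$.

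Let $B$ be the ball of radius $e^{\chi_i(a)}$ about $x_i$. By (S1), $f_i(B)$ lies in the ball of radius $Ce^{\chi_jf(x,a)}$ about $f_i(x_i)$. Apply this to the coarse inverse at $f(x,a)a_0$, for a fixed $a_0$ with $\chi_j(a_0)$ very negative. We find that $f_i(B)$ also contains a concentric ball of comparable radius. So, up to bounded error, $\chi_jf(x,a)$ depends only on $x_i$ and $\chi_i(a)$. Changing $x_i$ therefore changes every other term of $\sum_l\chi_lf=0$ by a bounded amount, and so it changes this term by a bounded amount too. Thus $\chi_jf(x,a)=\phi_i(\chi_i(a))+O(1)$ for some function $\phi_i$.

For $t\ge t'$, a ball of radius $e^t$ has packing and covering numbers comparable to $e^{t-t'}$ by balls of radius $e^{t'}$. Comparing the measures of the images gives $\phi_i(t)-\phi_i(t')=t-t'+O(1)$. Hence $\chi_j\circ L=\chi_i$, and $f_i$ multiplies distances by $e^{\chi_jf(1)}$ up to a bounded factor. Exactly one $N_i$ is not totally disconnected, and the others are pairwise inequivalent by Theorem \ref{thm:cooper}. So $j(i)=i$ and $L=1$, and we take $c=hf(1)$.
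\end{proof}

\subsection{Description of the quasi-isometry group}

\noindent{\it Proof of Theorem \ref{thm:QI}.}
By (S1), a product $\Phi$ of bilipschitz maps of the $N_i$ gives a quasi-isometry $(x,a)\mapsto(\Phi x,a)$ of $G$. It is a bounded distance from the identity only if $\Phi=1$. So we have an injective homomorphism $\prod Bilip(N_i)\to QI(G)$. It is onto by Proposition \ref{prop:product}, since $(x,a)$ and $(x,ca)$ are at distance $|c|$.
\qed

\section{Rigidity}

\noindent{\it Proof of Theorem \ref{thm:main}.}
By Lemma \ref{lem:model} and Theorem \ref{thm:coupling}, the group $H$ is amenable and has a coupling $\Omega_0$ with a model group $G$. Let $\mu$ be an ergodic $H$-invariant probability measure on $X=G\backslash\Omega_0$. Let $\alpha_0$ be the cocycle, and put $a_\g(z)=h(\alpha_0(z,\g))$.

The space $\Omega=(\Omega_0\times\Omega_0)/H$ is a coupling of $G$ with itself, where $y[\omega_1,\omega_2]x=[y\omega_1,x^{-1}\omega_2]$. The product measure gives it an invariant measure, to which we apply Theorem \ref{thm:tails}. The function $F(yz)=h(y)-\psi(z)$ on $\Omega$ satisfies $F(y\omega x)=h(y)+F(\omega)+L_\omega h(x)$. After a change on a null set we may assume that this holds strictly on an invariant conull set \cite[Appendix B]{Z}. Pull $F$ and $L$ back to $H$-invariant functions on $\Omega_0\times\Omega_0$. For almost all $z_1,z_2\in X$ we get
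\begin{equation}\label{eq:pair}
a_\g(z_1)-L(z_1,z_2)\,a_\g(z_2)=F(z_1,z_2)-F(z_1\cdot\g,z_2\cdot\g).
\end{equation}
Moreover $X\times X$ is exhausted by $H$-invariant sets on which $F$ has exponential tails.

On $\Omega_0^3$ consider $F_{12}+L_{12}F_{23}-F_{13}$, where subscripts indicate the arguments. It descends to $(X\times X\times\Omega_0)/H$, which has a finite measure invariant under the third copy of $G$. An element $x$ of that copy translates the function by $(L_{13}-L_{12}L_{23})h(x)$. Poincar\'e recurrence gives $L_{13}=L_{12}L_{23}$. So, modulo null sets, $L=1$ is an $H$-invariant equivalence relation on $X$ with finitely many classes. Let $X_1$ be a class of positive measure. Its stabilizer $H_1$ has finite index in $H$ and is ergodic on $X_1$. Normalize $\mu$ so that $\mu(X_1)=1$, and work on $X_1$.

By \eqref{eq:pair}, the differences $a_\g(z_1)-a_\g(z_2)$, $\g\in H_1$, are tight. Let $\theta_0(\g)$ be a coordinatewise median of $a_\g$. Then the functions $a_\g-\theta_0(\g)$ are tight, and the cocycle identity shows that $\theta_0$ is a quasimorphism. Let $\theta:H_1\to A$ be a homomorphism at bounded distance from it.

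Choose an invariant set $\mathcal Y\subset X_1\times X_1$ of positive measure on which $F$ has exponential tails. By ergodicity almost all slices $\{z_2:(z_1,z_2)\in\mathcal Y\}$ have the same measure $\zeta>0$. Choose $s_0$ so that $\mu\{\rho(a_\g-\theta(\g))>s_0\}<\zeta/2$ for all $\g\in H_1$. Then \eqref{eq:pair} gives, uniformly in $\g\in H_1$,
\begin{equation}\label{eq:conc}
\begin{aligned}
\tfrac\zeta2\,\mu\{\rho(a_\g-\theta(\g))>s+s_0\}
&\le\mu^2\{(z_1,z_2)\in\mathcal Y:\rho(a_\g(z_1)-a_\g(z_2))>s\}\\
&\le Ce^{-cs}.
\end{aligned}
\end{equation}

Let $K$ be a finitely generated subgroup of $\ker\theta$, and choose a geodesic word for each element of its $n$-ball. By \eqref{eq:conc} there is $C_1$, independent of $K$, with the following property for large $n$. For each such word, with probability at least $1/2$ all of its prefixes $\g$ satisfy $\rho(a_\g(z))\le C_1\log n$. So a single $z$ has this property for half of the words.

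The map $\alpha_0(z,\cdot)$ takes these words to paths as in Lemma \ref{lem:geom}(3), and it sends boundedly many elements of $H$ into any unit ball. Hence $K$ has polynomial growth of degree at most $d$, where $d$ is independent of $K$. By Gromov's theorem \cite{G}, $K$ is virtually nilpotent, of Hirsch length at most $d$. Since $\theta(H_1)$ is finitely generated abelian, $H$ is elementary amenable of finite Hirsch length. Theorem \ref{thm:alg}(2) completes the proof.
\qed

\medskip\noindent{\it Proof of Corollary \ref{cor:Finf}.}
The given solvable group has finite rank by Theorem \ref{thm:alg}(3), so Theorem \ref{thm:main} applies. Type $F_\infty$ is a quasi-isometry invariant. Thus $H$ has a bound on the orders of its finite subgroups, and $T$ is finite. The centralizer of $T$ has finite index and is virtually solvable of finite rank.
\qed

\medskip\noindent{\it Proof of Theorem \ref{thm:aff}.}
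The group $H$ is amenable and quasi-acts properly and coboundedly on $G=N\rtimes\Lambda$. By Proposition \ref{prop:product} it acts on each $N_i$. The height shifts $c$ form a quasimorphism, which is a bounded distance from a homomorphism $\theta:H\to A$ with cobounded image.

For each class containing a prime, $H$ acts on the space $\Q_{n_i}$ of components of $N_i$. An element $\g$ multiplies $n_i$-adic distances by $n_i^{-u_i(\theta\g)}$ up to a uniform factor, and the action is cocompact on distinct pairs. By Theorems \ref{thm:MSW} and \ref{thm:cooper}, we may conjugate it to a similarity action on $\Q_{m_i}$, where $m_i$ is a rational power of $n_i$. The similarity ratio is exactly $n_i^{-u_i(\theta\g)}$, since two homomorphisms at bounded distance are equal. It is an integral power of $m_i$, so $u_i\circ\theta$ is rational. Hence a finite index normal subgroup $H_1$ of $H$ has $\theta(H_1)$ of finite index in $\Lambda$. An element $\g\in H_1$ multiplies Haar measure on $\prod\Q_{m_i}$ by the rational number $\theta(\g)^{-1}$.

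The action $\g(x,a)=(\g x,\theta(\g)a)$ of $H_1$ on $G$ is a uniformly bounded distance from the quasi-action. So $H_0=H_1\cap\ker\theta$ acts properly and cocompactly on $N\cong\R\times\prod\Q_{m_i}$. A \emph{box} is a product $B$ of balls in the $\Q_{m_i}$. Its stabilizer $H_B$ in $H_0$ acts properly and coboundedly on $\R\times B$ by uniform coarse equivalences, so it is virtually infinite cyclic. The group $H_0$ is the directed union of the $H_B$, and these are all commensurable.

Fix $b\in H_0$ of infinite order. There is a homomorphism $\lambda:H_1\to\Q^*$ defined by $\g b^l\g^{-1}=b^{\lambda(\g)l}$ for sufficiently divisible $l$. Shrinking $H_1$, we may assume $\lambda>0$. Each $H_B$ is then finite-by-$\Z$. Setting $\tr(\g)=l'/l$ when $\g^l=b^{l'}$ and $l>0$ defines a homomorphism $\tr:H_0\to\Q$, on which $H_1$ acts through $\lambda$. Let $T$ be its kernel. Then $T_B=T\cap H_B$ is finite, and $\Theta_B=\tr(H_B)$ is infinite cyclic.

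By cocompactness there is a box $B$ such that $H_0$ is transitive on the boxes with the same radii. The same is then true of $\g B$ for $\g\in H_1$. For every box $B'\supset B$,
\begin{equation}\label{eq:index}
\vol(B')/\vol(B)=[H_{B'}:H_B]=[T_{B'}:T_B]\,[\Theta_{B'}:\Theta_B].
\end{equation}
Apply this to $B$ and $\g B$ inside a common box. Since $|T_{\g B}|=|T_B|$ and $\Theta_{\g B}=\lambda(\g)\Theta_B$, we get $\lambda(\g)=\vol(B)/\vol(\g B)=\theta(\g)$.

We claim that $T=T_B$. Fix a prime $p$ dividing $m_i$. Choose $\g\in H_1$ with $u_i(\theta\g)$ very negative, and adjust it by an element of $H_0$ so that $\g B$ meets $B$. Let $B'\supset B\cup\g B$ be a box with the same $i$-th factor as $\g B$. Since the $m_j$ are pairwise coprime, the $p$-part of $\vol(B')/\vol(B)$ is $|\theta(\g)|_p$. This number divides $[\Theta_{B'}:\Theta_B]$, because $\Theta_{B'}$ contains both $\Theta_B$ and $\theta(\g)\Theta_B$. By \eqref{eq:index}, $p$ does not divide $[T_{B'}:T_B]$. Such boxes $B'$ are cofinal, so this holds for every $B'\supset B$. No prime outside the $m_j$ can divide the index either, and the claim follows.

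Thus $T$ is finite. It is the set of torsion elements of $H_1$, so it is normal in $H$. The quotient $H_1/T$ is an extension of $\Lambda_1=\theta(H_1)$ by a nonzero subgroup of $\Q$, with the multiplication action. Since $H^2(\Lambda_1,\Q)=0$ for this nontrivial action, $H_1/T$ embeds in $\Q\rtimes\Lambda_1$. Being finitely generated, it lies in $\frac1l\Z[\Lambda_1]\rtimes\Lambda_1\cong\G(\Lambda_1)$ for some $l$. It has finite index there, because nonzero ideals of $\Z[\Lambda_1]$ have finite index. Finally $\Z[\Lambda_1]=\Z[\Lambda]$, so $\G(\Lambda_1)$ has finite index in $\G(\Lambda)$.
\qed

\medskip\noindent{\it Proof of Theorem \ref{thm:class}.}
If $\Lambda\cap\Lambda'$ has finite index in both groups, then $\G(\Lambda\cap\Lambda')$ has finite index in $\G(\Lambda)$ and $\G(\Lambda')$. Conversely, suppose these are quasi-isometric. They are torsion-free, so by Theorem \ref{thm:aff} they have isomorphic subgroups of finite index. Such a subgroup acts on its commutator subgroup, a nonzero subgroup of $\Q$, by a group of scalars which depends only on its isomorphism type. This group of scalars has finite index in both $\Lambda$ and $\Lambda'$.
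\qed

\end{document}
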